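\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nt}{\widetilde{N}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} #2\par\smallskip}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\lip}{lip}

\begin{document}
\title{The Regularity boundary value problem in Heisenberg groups}
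\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $L^p$ Regularity problem for the sub-Laplacian in every chord-arc domain of the Heisenberg group $\He^n$, $n\ge2$, for $p$ in an interval $(1,p_0)$. This includes all intrinsic Lipschitz domains, and extends to operators $\di(A\nabla\cdot)$ whose coefficients satisfy a Carleson condition of arbitrary size.

Without any connectivity assumption we prove that $(R)_p$ is equivalent to the adjoint Dirichlet problem $(D^*)_{p'}$, and that a weak type estimate always holds at $p=1$. This is the sub-elliptic counterpart of a theorem of Mourgoglou and Tolsa. The closest earlier result, by Orponen and Villa, treats $p=2$ in vertically invariant domains of $\He^1$. The restriction $n\ge 2$ in our theorems cannot be removed.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Regularity problem, that is, the Dirichlet problem for data with one derivative in $L^p$, for sub-elliptic operators
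\[
L=\di(A\nabla\cdot)=\sum_{i,j=1}^{2n}X_i(a_{ij}X_j\,\cdot)
\]
on rough domains $\Omega$ of the Heisenberg group $\He^n$. Here $X_1,\dots,X_{2n}$ are the horizontal vector fields. The main example is the sub-Laplacian, for which $A=I$.

For the Euclidean Laplacian the problem was solved in Lipschitz domains by Jerison and Kenig \cite{JK81} and Verchota \cite{Ver84}. Kenig and Pipher \cite{KP93} proved that $(R)_p$ implies $(D^*)_{p'}$ for general elliptic operators, and Shen \cite{She07} found a partial converse. Kenig's question about chord-arc domains stayed open for three decades, until Mourgoglou and Tolsa \cite{MT24} answered it with data in the Haj\l asz--Sobolev space. Coefficients satisfying a Carleson condition were then treated in \cite{DHP23,MPT22}. For parabolic equations, Dindo\v{s} and Dyer \cite{DD17} showed that $(R)_p$ implies $(D^*)_{p'}$ in time-varying domains, and \cite{DLP24} solves $(R)_p$ in Lipschitz cylinders.

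Much less is known in $\He^n$. Jerison \cite{Jer81} studied smooth domains and H\"older data. The potential theory of NTA domains is developed in \cite{CG98}, and \cite{CGN08} solves the $L^p$ Dirichlet problem under an outer ball condition. The only earlier $L^p$ Regularity theorem in non-smooth domains that we know of is due to Orponen and Villa \cite{OV20}. It concerns $p=2$ and \emph{flag domains} in $\He^1$, which are products of a Euclidean Lipschitz graph domain with the vertical axis. They ask for a theory of boundary value problems in intrinsic Lipschitz domains, and single out flag domains with $n\ge2$ as an open case. Their method differentiates fractionally along vertical lines, so it needs a vertically invariant domain. The proof in \cite{MT24} does not transfer either, since it starts from solvability in Lipschitz subdomains.

We settle the Regularity problem in chord-arc domains for all $n\ge2$. The matrix $A$ is real, measurable, not necessarily symmetric, and satisfies
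\begin{equation}\label{E:ell}
\kappa|v|^2\le A(x)v\cdot v,\qquad |A(x)|\le\kappa^{-1}.
\end{equation}
With $\delta$ the distance to $\partial\Omega$, we assume that for all $\xi\in\partial\Omega$ and $r>0$
\begin{equation}\label{E:DKP}
\int_{B(\xi,r)\cap\Omega}\osc_A(x)^2\frac{dx}{\delta(x)}\le Cr^{2n+1},\qquad
\osc_A(x)^2=\inf_{A'}\fint_{B(x,\delta(x)/2)}|A-A'|^2,
\end{equation}
where $A'$ runs over constant matrices and $C$ may be large. An \emph{admissible} domain has Ahlfors regular boundary and corkscrew points on both sides. We write $u_f$ for the solution with datum $f$. Full definitions are in Section 2.

\begin{theorem}\label{T:main}
Let $n\ge2$, let $\Omega\subset\He^n$ be admissible, and let $A$ satisfy \eqref{E:ell} and \eqref{E:DKP}.
\begin{enumerate}
\item For every compactly supported Lipschitz function $f$ on $\partial\Omega$,
\[
\|\Nt(\nabla u_f)\|_{L^{1,\infty}(\partial\Omega)}\lesssim\|f\|_{\dot M^{1,1}(\partial\Omega)}.
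\]
\item For $1<p<\infty$, the problem $(R)_p$ is solvable for $L$ if and only if $(D^*)_{p'}$ is solvable for $L^*=\di(A^T\nabla\cdot)$. In that case there is $\epsilon>0$ such that $(R)_s$ is solvable for all $1<s<p+\epsilon$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:CAD}
If in addition $\Omega$ is a chord-arc domain, then there is $p_0>1$ such that $(R)_p$ is solvable for all $1<p<p_0$.
\end{theorem}

\begin{corollary}\label{C:graph}
Let $\Omega\subset\He^n$, $n\ge2$, be an intrinsic Lipschitz domain and let $A$ be as above. Then for $1<p<p_0$ and $f\in C_c^1(\He^n)$,
\[
\|\Nt(\nabla u_f)\|_{L^p(\partial\Omega)}\lesssim\|\nabla_Tf\|_{L^p(\partial\Omega)},
\]
where $\nabla_Tf$ is the tangential part of the horizontal gradient. For the sub-Laplacian in a flag domain one can take $p_0>2$, and no exponent $p>2$ works for all flag domains.
\end{corollary}

In contrast with \cite{DD17,OV20}, no half derivative of the data is assumed. For $n=1$ both theorems fail already in a half-space (Proposition \ref{P:H1}). We do not treat the Neumann problem, and we do not decide whether $p=2$ is allowed in every intrinsic Lipschitz domain.

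Our starting point is the argument of \cite{DD17}, which builds on \cite{KP93}. There the maximum principle dominates a Green function by a solution with explicit data, and averages over boundary balls together with the Hardy--Littlewood maximal function replace pointwise bounds. We use this device in both directions of the equivalence. The converse direction needs two further ingredients. One is a Dorronsoro theorem on $\partial\Omega$, which we prove with the slicing method of Chousionis, Li and Young \cite{CLY22}. The other is an integration by parts in which the commutators $[X_i,X_j]$ cancel. Both use $n\ge2$.

Several other ideas come from the Euclidean theory. Duality with a Poisson problem is used in \cite{MPT22,Fen23}, a weak type endpoint appears in \cite{Gal25}, and the good-$\lambda$ argument follows \cite{She07}. Correcting the gradient of a regularised distance by Carleson errors is an idea of \cite{DM23,Fen22}.

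Section 2 contains the definitions and the Dorronsoro theorem. Section 3 collects estimates for solutions and constructs an extension of the data. Theorem \ref{T:main} is proved in Section 4, and the remaining statements in Section 5.

\section{Preliminaries}

Implicit constants depend only on $n$, the exponents, and the constants in the hypotheses on $\Omega$ and $A$. We put $m=2n+1$.

\subsection{The Heisenberg group}
Let $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. The group $\He^n$ is $\R^{2n}\times\R$ with the product $(z,t)(z',t')=(z+z',t+t'+\frac12z\cdot Jz')$. We write $\exp v=(v,0)$, and call $\{x\exp(se):s\in\R\}$ an \emph{$e$-line}. The vector fields $X_j=\partial_{z_j}-\frac12(Jz)_j\partial_t$ and $T=\partial_t$ satisfy
\[
[X_i,X_j]=J_{ij}T,\qquad [X_i,T]=0.
\]
Gradient and divergence are always taken with respect to the $X_j$.

We use the Kor\'anyi metric $d(x,y)=\|y^{-1}x\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$. Its balls are convex in $\R^{2n+1}$ and have volume $cr^{m+1}$. The Carnot--Carath\'eodory metric satisfies $d\le d_{cc}\le2d$. A function is \emph{affine} if it has the form $v\cdot z+c$. If $a$ is affine and $|\nabla a|=1$, then $\{a=0\}$ is a \emph{vertical hyperplane} and $|a|$ is the distance to it.

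\subsection{Admissible domains and intrinsic Lipschitz graphs}
Let $\Sigma=\partial\Omega$, $R_0=\diam\Sigma$ and $\sigma=\Ha^m|_\Sigma$. A \emph{boundary ball} is a ball $B=B(\xi,r)$ with $\xi\in\Sigma$, and then $\Delta=\Delta(\xi,r)=B\cap\Sigma$.

\begin{definition}
Let $\Omega$ be open, and either bounded or with unbounded boundary. It is \emph{admissible} if for every boundary ball with $r\le R_0$ we have $\sigma(\Delta)\sim r^m$, and both $B\cap\Omega$ and $B\setminus\overline\Omega$ contain a ball of radius $cr$. The centres of these balls are \emph{corkscrew points}.

An admissible $\Omega$ is a \emph{chord-arc domain} if any $x,y\in\Omega$ are joined in $\Omega$ by a curve of length at most $Cd(x,y)$ along which $\delta$ is at least $c$ times the length to the nearer endpoint.
\end{definition}

Following a horizontal line in both directions shows that $\delta\le R_0/2$ in $\Omega$. We fix a system of dyadic cubes on $\Sigma$ as in \cite{HK12}. We also fix a Whitney cover of $\Omega$ by balls $W_i=B(x_i,r_i/100)$, $r_i=\delta(x_i)$, with bounded overlap, and a smooth partition of unity $\varphi_i$ subordinate to it with $|\nabla^k\varphi_i|\lesssim r_i^{-k}$. Let $\xi_i\in\Sigma$ be a point nearest to $x_i$.

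\begin{definition}
A set $S$ is an \emph{intrinsic Lipschitz graph} if there are a unit vector $e_0$ and $\lambda_0<1$ such that $S$ meets every $e_0$-line and $|(z(x)-z(y))\cdot e_0|\le\lambda_0d_{cc}(x,y)$ for $x,y\in S$. The set $\{x\exp(se_0):x\in S,\ s>0\}$ is an \emph{intrinsic Lipschitz domain}.
\end{definition}

A flag domain $\mathcal O\times\R$, with $\mathcal O\subset\R^{2n}$ a Lipschitz graph domain, is an example. For a unit vector $e$ let $\PP_e=\{(z,t):z\perp e,Je\}$. This subgroup is isometric to $\He^{n-1}$ and commutes with $\exp(se)$.

\begin{lemma}[{\cite[Section 3]{CLY22}}]\label{L:graph}
An intrinsic Lipschitz graph $S$ is Ahlfors $m$-regular. Let $U$ be the set of unit vectors $e$ with $e\cdot e_0>(1+\lambda_0)/2$, and let $e\in U$.
\begin{enumerate}
\item The $e$-line through $x$ meets $S$ in a single point $\Pi_ex$, and $d(x,\Pi_ex)\lesssim d(x,S)$.
\item If $H$ is a vertical hyperplane whose unit normal $\nu$ satisfies $|\nu\cdot e|\gtrsim1$, then $\Pi_e:H\to S$ is a bijection taking Lebesgue measure to a measure comparable to $\Ha^m|_S$.
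\item The maps $y\mapsto\Pi_e(xy)$ are uniformly Lipschitz on $\PP_e$.
\end{enumerate}
\end{lemma}

In \cite{CLY22}, (2) is stated for $\nu=e_0$. The general case follows because projection along $e$-lines between two transversal vertical hyperplanes has constant Jacobian. Also (3) follows from (1), since the point $\Pi_e(xy)y^{-1}y'$ lies on the $e$-line through $xy'$.

\subsection{Non-tangential cones and maximal functions}
Let $\Gamma(\xi)=\{x\in\Omega:d(x,\xi)<2\delta(x)\}$ and
\[
N(u)(\xi)=\sup_{\Gamma(\xi)}|u|,\qquad \Nt(u)(\xi)=\sup_{x\in\Gamma(\xi)}\Big(\fint_{B(x,\delta(x)/2)}|u|^2\Big)^{1/2}.
\]
The Hardy--Littlewood maximal operator on $\Sigma$ is denoted by $M$. Summing over Whitney balls gives, for a boundary ball of radius $r$,
\begin{equation}\label{E:tent}
\int_{B\cap\Omega}|u|\lesssim r\int_{C\Delta}\Nt(u)\,d\sigma,
\end{equation}
and likewise with $N$. For $u$ continuous up to the boundary we also use the Calder\'on maximal function
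\[
\M_ru(\xi)=\sup_{0<s<r}s^{-m-2}\int_{B(\xi,s)\cap\Omega}|u-u(\xi)|,\qquad \M=\M_\infty.
\]
Put $I(u,B)=\inf_c\int_{B\cap\Omega}|u-c|$. The means of $u$ over $B(\xi,2^{-k}s)\cap\Omega$ tend to $u(\xi)$, so telescoping gives
\begin{equation}\label{E:sharp}
\M u(\xi)\lesssim\sup_{s\le2R_0}s^{-m-2}I(u,B(\xi,s)).
\end{equation}

\subsection{Sobolev space on $\partial\Omega$}

\begin{definition}
A function $g\ge0$ is a \emph{Haj\l asz gradient} of $f$ if
\[
|f(\xi)-f(\eta)|\le d(\xi,\eta)(g(\xi)+g(\eta))
\]
for all $\xi,\eta\in\Sigma$ outside a null set. We set $\|f\|_{\dot M^{1,p}}=\inf_g\|g\|_{L^p(\sigma)}$.
\end{definition}

Let $f$ be $1$-Lipschitz on $\He^n$. For an Ahlfors $m$-regular set $S$ and $\xi\in S$ put
\[
\beta_S(\xi,r)^2=\inf_a\int_{S\cap B(\xi,r)}\frac{a^2}{r^{m+2}}\,d\Ha^m,\qquad
\gamma_S(\xi,r)^2=\inf_\ell\int_{S\cap B(\xi,r)}\frac{|f-\ell|^2}{r^{m+2}}\,d\Ha^m.
\]
Here $a$ and $\ell$ are affine, $|\nabla a|=1$, and $|\nabla\ell|\le C_0$ for a large constant $C_0$. Both quantities are bounded. We call $\theta(\xi,r)$ \emph{square Carleson} on $S$ if
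\[
\int_0^R\int_{S\cap B(\xi_0,R)}\theta^2\,d\Ha^m\frac{dr}r\lesssim R^m\qquad(\xi_0\in S,\ R\lesssim\diam S).
\]
We use three published results.
\begin{itemize}
\item[(F1)] If $n\ge2$ and $S$ is an intrinsic Lipschitz graph, then $\beta_S$ is square Carleson \cite{CLY22}.
\item[(F2)] If $\Omega$ is admissible, then for each $\Delta$ of radius $r<R_0$ there is an intrinsic Lipschitz graph $S$, with uniform $\lambda_0$, such that $\sigma(\Delta\cap S)\gtrsim r^m$ \cite{FOR20}.
\item[(F3)] If $\phi$ is $1$-Lipschitz on $\He^k$, $k\ge1$, then
\[
\int_0^R\int_{B(0,R)}\inf_{\ell\text{ affine}}\fint_{B(y,r)}|\phi-\ell|^2\,dy\,\frac{dr}{r^3}\lesssim R^{2k+2}.
\]
This is the $L^2$ inequality of \cite{FO20} applied to a cut-off of $\phi-\phi(0)$.
\end{itemize}

\begin{theorem}\label{T:Dor}
If $n\ge2$ and $\Omega$ is admissible, then $\beta_\Sigma$ and $\gamma_\Sigma$ are square Carleson on $\Sigma$, uniformly over $1$-Lipschitz functions $f$.
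\end{theorem}

\begin{proof}
We first bound $\gamma_S$ for an intrinsic Lipschitz graph $S$.

\step{1}{Slices.}
For $e\in U$ let $f_e=f\circ\Pi_e$ and
\[
\gamma_e(x,r)^2=r^{-2}\inf_{\ell\text{ affine}}\fint_{\PP_e\cap B(0,r)}|f_e(xy)-\ell(y)|^2\,dy.
\]
This is constant along $e$-lines. By Lemma \ref{L:graph}(3), (F3) applies on each coset $\exp(sJe)\PP_e$. These cosets foliate $e^\perp\times\R$. Translate the centre of a given ball to $0$, integrate in $s$ and use Lemma \ref{L:graph}(2). It follows that $\gamma_e$ is square Carleson on $S$.

\step{2}{Combining four directions.}
Fix a set $\mathcal E\subset U$ of four linearly independent vectors. We claim that, for a large constant $K$,
\begin{equation}\label{E:comb}
\gamma_S(\xi,r)^2\lesssim\vartheta^2:=\beta_S(\xi,Kr)^2+\sum_{e\in\mathcal E}\fint_{S\cap B(\xi,Kr)}\gamma_e(\cdot,Kr)^2\,d\Ha^m.
\end{equation}
By (F1), Step 1 and Fubini's theorem, this makes $\gamma_S$ square Carleson.

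We may assume that $\xi=0$, $r=1$ and that $\vartheta$ is small. Let $a$ realise $\beta_S(0,K)$, and put $\nu=\nabla a$ and $H=\{a=0\}$. By Ahlfors regularity $|a|$ is uniformly small on $S\cap B(0,K/2)$. The point $\Pi_e(\exp\nu)=\exp\nu\exp(se)$ has $|s|\lesssim1$, and the value of $a$ there is $a(0)+1+s\,e\cdot\nu$. Hence $|e\cdot\nu|\gtrsim1$ for $e\in\mathcal E$, and $d(x,\Pi_ex)\sim|a(\Pi_ex)|$ for $x\in H$. On the cylinder $Z=\{(z,t)\in H:|z|<2,\ |t|<4\}$ we therefore have
\begin{equation}\label{E:move}
\|f-f_e\|_{L^2(Z)}\le\|d(\cdot,\Pi_e\cdot)\|_{L^2(Z)}\lesssim\vartheta.
\end{equation}

Let $H_s=H\cap\{z\cdot Je=s\}$, and let $Z'$ be the Euclidean unit neighbourhood of $Z$ in $H$. For $x\in H_s\cap Z'$ the map
\[
y\mapsto xy\exp\Big(-\frac{\nu\cdot z(y)}{\nu\cdot e}\,e\Big)
\]
is a bijection from $\PP_e$ to $H_s$. In Euclidean coordinates it has degree one and is uniformly bi-Lipschitz. It preserves the class of affine functions, and $f_e$ takes the value $f_e(xy)$ at the image of $y$. Thus $\inf_\ell\|f_e-\ell\|_{L^2(Z\cap H_s)}\lesssim\gamma_e(x,K)$. Averaging in $x$, integrating in $s$ and using Lemma \ref{L:graph}(2), we get
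\[
\int\inf_\ell\|f_e-\ell\|^2_{L^2(Z\cap H_s)}\,ds\lesssim\vartheta^2.
\]
Let $v\perp\nu,Je$ be a unit vector. The Euclidean derivatives $\partial_t$ and $\partial_v^2$ act along the slices $H_s$ and annihilate affine functions. Pairing with a test function slice by slice and using \eqref{E:move}, we obtain
\begin{equation}\label{E:neg}
\|\partial_tf\|_{W^{-1,2}(Z)}+\|\partial_v^2f\|_{W^{-2,2}(Z)}\lesssim\vartheta.
\end{equation}

The four vectors $Je$ span at least three dimensions modulo $\nu$. So the subspaces $\{\nu,Je\}^\perp$ include three distinct hyperplanes of $\nu^\perp$. A quadratic form vanishing on three distinct hyperplanes is zero. Hence the tensors $v\otimes v$ occurring in \eqref{E:neg} span all symmetric tensors on $\nu^\perp$, uniformly in $\nu$ by compactness. Every second derivative of $f|_Z$ is therefore $O(\vartheta)$ in $W^{-2,2}(Z)$.

Ne\v{c}as' inequality \cite{Nec66} states that
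\[
\inf_{\deg P\le1}\|f-P\|_{L^2(Z)}\lesssim\sum_{|\alpha|=2}\|\partial^\alpha f\|_{W^{-2,2}(Z)}.
\]
By \eqref{E:neg}, the coefficient of $t$ in the best $P$ is $O(\vartheta)$. Dropping it gives an affine $\ell$, constant in the direction $\nu$, with $\|f-\ell\|_{L^2(Z)}\lesssim\vartheta$. Since $f-f(0)$ is bounded on $Z$, we have $|\nabla\ell|\le C_0$. Finally $\Pi_e(Z)\supset S\cap B(0,1)$, and \eqref{E:move} transfers the estimate to $S$. This proves \eqref{E:comb}.

\step{3}{Big pieces.}
We follow \cite[Part IV, Chapter 1]{DS93}. Let $Q_0$ be a dyadic cube of size $R$. By (F2) there is a graph $S$ with $\sigma(Q_0\cap S)\gtrsim R^m$. Put $\rho=d(\cdot,S)$. For $\xi\in Q_0\cap S$, $r\lesssim R$ and a $C$-Lipschitz function $\phi$,
\begin{equation}\label{E:transfer}
\int_{\Delta(\xi,r)}\phi^2\,d\sigma\lesssim\int_{S\cap B(\xi,3r)}\phi^2\,d\Ha^m+\int_{\Delta(\xi,3r)}\rho^2\,d\sigma.
\end{equation}
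Indeed, choose disjoint balls $B_j=B(\eta_j,2\rho(\eta_j))$, centred in $\Delta(\xi,r)\setminus S$, such that the $5B_j$ cover this set. Then
\[
\int_{5B_j}\phi^2d\sigma\lesssim\rho(\eta_j)^m\big(\inf_{B_j}\phi^2+\rho(\eta_j)^2\big)\lesssim\int_{S\cap B_j}\phi^2d\Ha^m+\int_{B_j}\rho^2d\sigma,
\]
and we sum in $j$.

Let $\theta=\beta_\Sigma+\gamma_\Sigma$ and apply \eqref{E:transfer} to $a$ and to $f-\ell$. Since $\rho<3r$ on $\Delta(\xi,3r)$,
\[
\int_{Q_0\cap S}\int_0^{CR}\theta^2\frac{dr}r\,d\sigma\lesssim R^m+\int_{\{d(\cdot,Q_0)<3CR,\ \rho>0\}}\rho^2\int_{\rho/3}^\infty\frac{dr}{r^3}\,d\sigma\lesssim R^m.
\]
For a cube $Q$ let $\theta_Q$ be the value of $\theta$ on a concentric ball which is a fixed large multiple of $Q$. The value of $\theta$ on a ball is controlled by its value on any larger ball of comparable radius. By Chebyshev's inequality, $\sum_{\xi\in Q\subset Q_0}\theta_Q^2\le C$ for $\xi$ in a fixed proportion of every cube $Q_0$. The John--Nirenberg lemma \cite[Lemma IV.1.12]{DS93} says that this implies $\sum_{Q\subset Q_0}\theta_Q^2\sigma(Q)\lesssim\sigma(Q_0)$, which is the assertion.
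\end{proof}

On graphs the Haj\l asz norm is controlled by a local quantity. Put $\lip f(\xi)=\limsup_{\Sigma\ni\eta\to\xi}|f(\eta)-f(\xi)|/d(\eta,\xi)$.

\begin{lemma}\label{L:PI}
If $n\ge2$ and $\Sigma$ is an intrinsic Lipschitz graph, then $\|f\|_{\dot M^{1,p}}\lesssim\|\lip f\|_{L^p}$ for Lipschitz $f$ and $1<p<\infty$.
\end{lemma}

\begin{proof}
It suffices to prove $\inf_c\int_\Delta|f-c|\,d\sigma\lesssim r\int_{C\Delta}\lip f\,d\sigma$, since telescoping then shows that $CM(\lip f)$ is a Haj\l asz gradient. Let $\Delta=\Delta(0,1)$, let $K$ be large, and put $\vartheta=\int_{CK\Delta}\lip f\,d\sigma$. For $e\in U$, apply the Poincar\'e inequality \cite{Jer86} to $f\circ\Pi_e$ on each coset $\exp(sJe)\PP_e$ and integrate in $s$. This gives a function $c_e$ of one variable with
\[
\int_{K\Delta}|f-c_e(z\cdot Je)|\,d\sigma\lesssim\vartheta.
\]
As $n\ge2$, we can fix distinct $e,e'\in U$ with $e\cdot Je'=0$. Then $z\cdot Je$ and $z\cdot Je'$ are constant along $e$-lines, and are independent linear coordinates on $e^\perp\times\R$. By Lemma \ref{L:graph}(2),
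\[
\int_{-1}^1\int_{-1}^1|c_e(s)-c_{e'}(s')|\,ds\,ds'\lesssim\vartheta.
\]
Take $c=c_{e'}(s')$ for a suitable $s'$.
\end{proof}

\subsection{$L^p$ Regularity and $L^p$ Dirichlet problems}
Let $\dot W_0$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_{L^2}$. For $f$ Lipschitz with compact support, $u_f$ is the Lax--Milgram solution of $Lu=0$ with $u-f\in\dot W_0$. It depends only on $f|_\Sigma$, is continuous on $\overline\Omega$, and tends to $0$ at infinity. By the maximum principle $u_f(x)=\int f\,d\omega^x$ for a positive measure $\omega^x$ of mass at most $1$. This formula defines $u_f$ for $f\in C_0(\Sigma)$.

For bounded $h$ with bounded support, $Gh\in\dot W_0$ is the solution of $Lv=-h$. A star marks the corresponding objects for $L^*$.

\begin{definition}
The problem $(R)_p$ is \emph{solvable} if $\|\Nt(\nabla u_f)\|_{L^p}\lesssim\|f\|_{\dot M^{1,p}}$ for all compactly supported Lipschitz $f$. The problem $(D^*)_{p'}$ is \emph{solvable} if $\|N(u_f^*)\|_{L^{p'}}\lesssim\|f\|_{L^{p'}}$ for all $f\in C_c(\Sigma)$.
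\end{definition}

\section{Basic Results and Interior Estimates}

Throughout, $\Omega$ is admissible and $A=I$ outside $\Omega$. The first three lemmas use only \eqref{E:ell} and hold for all $n\ge1$. We begin with the De Giorgi--Moser theory. Solutions that vanish on part of $\Sigma$ are understood to do so continuously, and are extended by zero.

\begin{lemma}[see \cite{CDG93,Dan95}]\label{L:std}
The following hold for $L$ and for $L^*$, where $B$ has radius $r$.
\begin{enumerate}
\item A subsolution $w\ge0$ in $2B$ satisfies $\sup_Bw+r(\fint_B|\nabla w|^2)^{1/2}\lesssim\fint_{2B}w$.
\item A supersolution $w\ge0$ in $2B$ satisfies $\fint_Bw\lesssim\inf_Bw$.
\item Let $B=B(\xi,r)$ be a boundary ball with $r\le R_0$, and let $w$ be a solution in $B\cap\Omega$ vanishing on $\Delta$. Then $|w|$ is a subsolution in $B$, and $|w(x)|\lesssim(d(x,\xi)/r)^\alpha\sup_B|w|$ for some $\alpha>0$.
\item If $|h|\le\one_B$, then $|Gh|\le G\one_B\lesssim r^2$.
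\end{enumerate}
\end{lemma}

Applying (1) to $|u_f-f(\xi)|$ gives
\begin{equation}\label{E:NM}
\Nt(\nabla u_f)\lesssim\M u_f.
\end{equation}
For $x\in\Omega$ let $W_x=B(x,\delta(x)/2)$, and let $G_x=G(\one_{W_x}/|W_x|)$ be the averaged Green function.

\begin{lemma}[Green function and harmonic measure]\label{L:comp}
There is $K_0\ge4$ such that the following hold for every boundary ball $B$, of radius $s$, and every $x\in\Omega$.
\begin{enumerate}
\item There is a Lipschitz $\phi_B$ with $0\le\phi_B\le\one_{K_0\Delta}$ and $u^*_{\phi_B}\ge1/2$ on $\overline B\cap\Omega$.
\item If $|h|\le\one_B$, then $|G^*h(x)|\lesssim s^2\omega^{*x}(K_0\Delta)$.
\item $\int_BG_x\lesssim s^2\omega^{*x}(K_0\Delta)$. If $4B\cap W_x=\emptyset$, then $s^2\omega^{*x}(\Delta)\lesssim\int_{4B}G_x$.
\item If $\M_rG_x$ is integrable on $\Delta$ for some $r>0$, then $d\omega^{*x}\lesssim\M_rG_x\,d\sigma$ on $\Delta$.
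\end{enumerate}
\end{lemma}

\begin{proof}
Take $\phi_B=1$ on $\frac12K_0\Delta$ and apply Lemma \ref{L:std}(3) to $1-u^*_{\phi_B}$. This function is zero if $K_0s>2R_0$. This proves (1).

For large $C$, the function $(G^*\one_B-Cs^2u^*_{\phi_B})_+$ belongs to $\dot W_0$ and vanishes on $B$. Using it as a test function shows that it is zero, which gives (2).

The first part of (3) follows from $\int_BG_x=\fint_{W_x}G^*\one_B$, (2) and Harnack's inequality. For the second, let $\one_B\le\psi\le\one_{2B}$ with $|\nabla\psi|\lesssim1/s$. Then
\[
\omega^{*x}(\Delta)\lesssim\fint_{W_x}(u^*_\psi-\psi)=-\int A\nabla G_x\cdot\nabla\psi\lesssim s^{-2}\int_{4B}G_x.
\]
Finally, for $0\le\phi\in C_c(\Delta)$, Fubini's theorem gives
\[
\int\phi\,d\omega^{*x}\lesssim\liminf_{\rho\to0}\int\phi(\eta)\rho^{-m}\omega^{*x}(\Delta(\eta,\rho))\,d\sigma(\eta),
\]
so (4) follows from (3).
\end{proof}

\begin{lemma}[Carleson estimate, cf.\ \cite{CFMS81,CG98}]\label{L:carl}
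Let $\Omega$ be a chord-arc domain, $K$ a large constant, and $B=B(\xi,r)$ a boundary ball with $r\le R_0$. If $w\ge0$ is a solution in $KB\cap\Omega$ vanishing on $K\Delta$, then $\sup_Bw\lesssim w(V)$ for every $V\in B\cap\Omega$ with $\delta(V)\gtrsim r$.
\end{lemma}

\begin{proof}
Harnack chains give $w\lesssim(r/\delta)^kw(V)$ in $2B$, for some $k$. Put $\rho=2-d(\cdot,\xi)/r$, and let $x$ maximise $\rho^kw$ in $\overline{2B}$. We may assume that the maximum is positive. If $\delta(x)\le\epsilon r\rho(x)$, then Lemma \ref{L:std}(3), applied inside $B(x,r\rho(x)/2)$, gives $w(x)\le C\epsilon^\alpha2^kw(x)$. This is impossible for small $\epsilon$. So $\delta(x)>\epsilon r\rho(x)$, and $\rho(x)^kw(x)\lesssim w(V)$.
\end{proof}

For the rest of this section $n\ge2$ and \eqref{E:DKP} holds. A measure $\mu$ on $\Omega$ is \emph{Carleson} if $\mu(B)\lesssim r^m$ for all boundary balls. We call a scalar or matrix function $\theta$ \emph{negligible} if it is bounded and $|\theta|^2\delta^{-1}dx$ is Carleson. We call a locally Lipschitz function $b$ \emph{slow} if it is bounded and $\delta\nabla b$ is negligible. Products and Lipschitz functions of slow functions are slow.

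Put $A_0=\sum_i\varphi_i\fint_{W_i}A$. This matrix satisfies \eqref{E:ell}. For $x\in W_i$, the ball $W_x$ contains $W_i$ and its neighbours. Hence $\delta|\nabla A_0|\lesssim\osc_A$ and $\int_{W_i}|A-A_0|^2\lesssim\int_{W_i}\osc_A^2$. So $A_0$ is slow and $A-A_0$ is negligible.

\begin{lemma}[Regularised distance and extension]\label{L:D}
There is a smooth function $D\sim\delta$ on $\Omega$ such that $\nabla D$ is slow and $|\nabla D|^2-1$ is negligible. For each $1$-Lipschitz $f$ on $\He^n$ there is a smooth $F_0$ on $\Omega$ such that $|F_0-f|\lesssim\delta$ and $\nabla F_0$ is slow.
\end{lemma}

\begin{proof}
Call $i$ \emph{flat} if $\beta_\Sigma(\xi_i,10r_i)$ is smaller than a small constant, and then let $a_i$ realise it. By Ahlfors regularity, $|a_i|\le\epsilon r_i$ on $\Delta(\xi_i,5r_i)$, with $\epsilon$ small. The two convex sets $B(\xi_i,5r_i)\cap\{\pm a_i>\epsilon r_i\}$ miss $\Sigma$. Each corkscrew ball of $B(\xi_i,r_i)$ meets one of them, so one lies in $\Omega$ and the other outside. Choose the sign so that $a_i>0$ on the former. Since $B(x_i,r_i)\subset\Omega$, we get $r_i/2\le a_i\le2r_i$ on $W_i$.

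For flat $i$, take a minimiser for $\gamma_\Sigma(\xi_i,10r_i)$ and subtract a bounded multiple of $a_i$, to obtain $\ell_i$ with $\nabla\ell_i\perp\nabla a_i$. For the other $i$ let $a_i=r_i$ and $\ell_i=f(\xi_i)$ be constants. Put
\[
\theta_i=\sum_{j:\,W_j\cap W_i\neq\emptyset}(\beta_\Sigma+\gamma_\Sigma)(\xi_j,10r_j).
\]
By Theorem \ref{T:Dor}, $\sum\theta_i\one_{W_i}$ is negligible. We claim that if $W_i$ meets $W_j$, then
\begin{equation}\label{E:coh}
|a_i-a_j|+|\ell_i-\ell_j|\lesssim\theta_ir_i\quad\text{on }B(\xi_i,2r_i).
\end{equation}
The left side is $O(r_i)$, so we may assume that $\theta_i$ is small. Then $i$ and $j$ are flat.

Rescale so that $r_i=1$, and let $\Delta=\Delta(\xi_i,1)$. Suppose that $\ell$ is affine, $\nabla\ell\perp\nabla a_i$, $0<|\nabla\ell|\lesssim1$ and $\int_\Delta|\ell|\,d\sigma\lesssim\theta_i$. The $\rho$-neighbourhood of
\[
\Delta\cap\{|a_i|\le\rho,\ |\ell|\le\rho|\nabla\ell|\}
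\]
has volume $O(\rho^2)$. So this set is covered by $O(\rho^{1-m})$ balls of radius $\rho$, and has $\sigma$-measure $O(\rho)$. Fixing $\rho$ small, we find $1\lesssim\int_\Delta(|a_i|+|\ell|/|\nabla\ell|)\,d\sigma$. Hence $|\nabla\ell|\lesssim\theta_i$.

Apply this to $a_j$ and to $\ell_i-\ell_j$, after subtracting multiples of $a_i$. First, $a_j=\pm a_i+O(\theta_i)$, and the sign is $+$ because both functions are $\gtrsim1$ on $W_i\cap W_j$. Next, the part of $\nabla(\ell_i-\ell_j)$ orthogonal to $\nabla a_i$ is $O(\theta_i)$. Its component along $\nabla a_i$ equals $\nabla\ell_j\cdot(\nabla a_j-\nabla a_i)$, which is also $O(\theta_i)$. As $\int_\Delta|\ell_i-\ell_j|\,d\sigma\lesssim\theta_i$, \eqref{E:coh} follows.

Set $D=\sum\varphi_ia_i$ and $F_0=\sum\varphi_i\ell_i$. By \eqref{E:coh}, on $W_i$
\[
|\nabla^k(D-a_i)|+|\nabla^k(F_0-\ell_i)|\lesssim\theta_ir_i^{1-k},\qquad k=0,1,2.
\]
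This gives all the assertions.
\end{proof}

From now on $\nu=\nabla D$.

\begin{lemma}[Integration by parts]\label{L:ibp}
\
\begin{enumerate}
\item If $V$ is a slow vector field and $V\cdot\nu$ is negligible, then $\di V=\di E$ in $\Omega$ for a negligible field $E$ supported in $\supp V$.
\item We have $\di\nu=\di E+E_0$, where $E$ is negligible and $|E_0|\,dx$ is Carleson.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\chi\in C_c^\infty(1/2,2)$ with $\chi(1)=1$, and put $V'=\chi(|\nu|^2)\big(V-|\nu|^{-2}(V\cdot\nu)\nu\big)$. Then $V'$ is slow, $V'\perp\nu$, and $V-V'$ is negligible. Let $P$ be the orthogonal projection onto $\{\nu,J\nu\}^\perp$. It commutes with $J$, so $\langle PJP,J\rangle=2n-2$ in the Hilbert--Schmidt product. Define
\[
Y_0=\frac{V'\nu^T-\nu V'^T}{|\nu|^2},\qquad Y=Y_0-\frac{\langle Y_0,J\rangle}{2n-2}\,PJP,
\]
with $Y=0$ where $\nu=0$. The matrix $Y$ is slow and antisymmetric, $Y\nu=V'$, and $\langle Y,J\rangle=0$. For a test function $\phi$ we thus have $\sum Y_{ij}X_jX_i\phi=-\frac12\langle Y,J\rangle T\phi=0$. Therefore
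\[
\int V'\cdot\nabla\phi=\sum_{i,j}\int Y_{ij}\,X_jD\,X_i\phi=-\sum_{i,j}\int D\,X_jY_{ij}\,X_i\phi.
\]
Take $E_i=(V-V')_i-D\sum_jX_jY_{ij}$.

(2) Let $\rho=|\nu|^2-1$, $H=\di\nu$ and $\theta=|\rho|+\delta|\nabla\nu|$. Then $\theta$ is negligible and $|H|+|TD|+|\nabla\rho|\lesssim\theta/\delta$. The commutation relations give the Bochner identity
\[
\tfrac12\di\nabla\rho=|\nabla\nu|^2+\nu\cdot\nabla H+2J\nu\cdot\nabla TD.
\]
Multiply it by $D$, and write $\equiv$ for equality modulo $\di O(\theta)+O(\theta^2/\delta)$. Clearly $D|\nabla\nu|^2\equiv0$. Since $J\nu\cdot\nabla D=0$,
\begin{align*}
D\di\nabla\rho&=\di(D\nabla\rho-\rho\nu)+\rho H\equiv0,\\
D\,J\nu\cdot\nabla TD&=\di(D\,TD\,J\nu)-D\,TD\di(J\nu)\equiv0,\\
D\,\nu\cdot\nabla H&=\di(DH\nu)-(1+\rho)H-DH^2\equiv-H.
\end{align*}
Hence $H\equiv0$.
\end{proof}

Let $b=1/\max(A_0\nu\cdot\nu,\kappa/2)$. Then $b$ is slow and $b\sim1$. The function $1-bA_0\nu\cdot\nu$ vanishes where $|\nu|^2\ge1/2$, so it is negligible. The next proof follows the pattern of \cite{KP01}.

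\begin{lemma}[Carleson measure estimate]\label{L:CME}
Suppose that $L^*v=-h$ in $\Omega$, $|v|\lesssim1$, $h$ is locally bounded, and $\delta|h|\,dx$ is Carleson. Then $\delta|\nabla v|^2dx$ is Carleson.
\end{lemma}

\begin{proof}
Let $B$ be a boundary ball of radius $r$. Take Lipschitz cut-offs $0\le\zeta\le1$, compactly supported in $2B\cap\Omega$ and equal to $1$ on $B\cap\Omega\cap\{\delta>\epsilon\}$, with $|\nabla\zeta|\lesssim1/\delta$ and $\int|\nabla\zeta|\lesssim r^m$. They exist because $|2B\cap\{\delta<\epsilon\}|\lesssim\epsilon r^m$. Put $\mathcal I=\int\delta\zeta^2|\nabla v|^2$. Testing the equation with $vbD\zeta^2$ gives
\[
\mathcal I\lesssim\int\delta|h|\zeta^2+\int|\nabla v|\big(\zeta^2\delta|\nabla b|+\zeta^2|A-A_0|+\zeta\delta|\nabla\zeta|\big)+\Big|\int\zeta^2bA_0\nu\cdot\nabla(v^2)\Big|.
\]
The first two terms are $O(r^m+r^{m/2}\mathcal I^{1/2})$. Apply Lemma \ref{L:ibp}(1) to $bA_0\nu-\nu$ and add Lemma \ref{L:ibp}(2). This gives $\di(bA_0\nu)=\di E+E_0$, with $E$ negligible and $|E_0|dx$ Carleson. Testing this identity with $\zeta^2v^2$ bounds the last term by a constant times
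\[
\int|\nabla\zeta|+\int\zeta^2|E||\nabla v|+\int\zeta^2|E_0|\lesssim r^m+r^{m/2}\mathcal I^{1/2}.
\]
So $\mathcal I\lesssim r^m$, and we let $\epsilon\to0$.
\end{proof}

\begin{lemma}[Approximate solution]\label{L:ext}
Let $B$ be a boundary ball of radius $r\le2R_0$. Let $f$ be $1$-Lipschitz on $\Sigma$, with $|f|\le r\one_\Delta$. Then $f$ has a $C$-Lipschitz extension $F$ to $\overline\Omega$, supported in $2B$, such that $LF=\di E$ for a negligible field $E$ supported in $2B$.
\end{lemma}

\begin{proof}
Extend $f$ to a $1$-Lipschitz function on $\He^n$ with $|f|\le r$. Let $F_1=\psi F_0$, where $\psi$ is a smooth cut-off equal to $1$ on $B$ and supported in $2B$. As $(\delta/r)\one_{2B}$ is negligible, $\nabla F_1$ is slow. Put
\[
b_1=b\,A_0\nabla F_1\cdot\nu,\qquad F=F_1-b_1D.
\]
Then $|\nabla F|\lesssim1$ and $|F-\psi f|\lesssim\delta$, so $F$ is a Lipschitz extension of $f$. Up to a negligible field, $A\nabla F$ equals the slow field $V=A_0\nabla F_1-b_1A_0\nu$. Since $V\cdot\nu=(A_0\nabla F_1\cdot\nu)(1-bA_0\nu\cdot\nu)$ is negligible, Lemma \ref{L:ibp}(1) applies.
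\end{proof}

\section{Proof of Theorem \ref{T:main}}

We show that both boundary value problems are equivalent to a local estimate for solutions vanishing on a surface ball. Steps 1--4 use only \eqref{E:ell} and hold for all $n\ge1$.

\step{1}{The local estimate and its self-improvement.}
We say that $(V)_p$ holds if
\begin{equation}\label{E:V}
\Big(\fint_\Delta(\M_rw)^p\,d\sigma\Big)^{1/p}\lesssim r^{-m-2}\int_{4B}|w|
\end{equation}
whenever $B$ is a boundary ball of radius $r\le R_0$, $Lw=0$ in $4B\cap\Omega$, and $w$ vanishes on $4\Delta$. To verify $(V)_p$ it is enough to fix a large $K$, assume that $r\le R_0/K$ and that $w$ is such a solution in $KB$, and bound the left side by $r^{-1}\sup_{KB}|w|$. This follows by covering $\Delta$ with balls of radius $r/K$ and using Lemma \ref{L:std}(1).

We claim that $(V)_p$ implies $(V)_q$ for some $q>p$. Let $a$ be the right side of \eqref{E:V} and put $h=\M_rw+a$. By covering, $\fint_{2\Delta}h^p\,d\sigma\lesssim a^p$. Let $\Delta'$ have centre in $\frac32\Delta$ and radius $\rho\le r/10$. For $\eta,\eta'\in\Delta'$ we have $h(\eta)\le\M_\rho w(\eta)+Ch(\eta')$. So \eqref{E:V} on $\Delta'$ gives $(\fint_{\Delta'}h^p\,d\sigma)^{1/p}\lesssim\inf_{\Delta'}h$. This is a reverse H\"older inequality. Gehring's lemma in doubling metric spaces \cite{ZG05} now gives $\fint_\Delta h^q\,d\sigma\lesssim a^q$ for some $q>p$.

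\step{2}{$(R)_p$ implies $(V)_p$.}
This is the argument of \cite{DD17}. Let $B=B(\xi,r)$ with $r\ll R_0$. By Ahlfors regularity there is a point of $\Sigma$ at distance between $7r$ and $Kr$ from $\xi$, for a fixed $K$. Choose a $C/r$-Lipschitz function $0\le f\le1$ which equals $1$ on $2K\Delta\setminus5\Delta$, and vanishes on $4\Delta$ and outside $3K\Delta$. Then $Cr^{-1}\one_{3K\Delta}$ is a Haj\l asz gradient of $f$. So $u=u_f$ satisfies
\[
\|\Nt(\nabla u)\|_{L^p}\lesssim r^{m/p-1}.
\]

In the connected shell $2KB\setminus\overline{5B}$, extend $u$ by $1$ outside $\Omega$. This is a non-negative supersolution, equal to $1$ on an exterior corkscrew ball of radius $cr$. Lemma \ref{L:std}(2), used along a chain of balls, gives $u\gtrsim1$ on $\Omega\cap\partial(6B)$. Let $w$ be a solution in $8B\cap\Omega$ vanishing on $8\Delta$, with $|w|\le1$. By the maximum principle $|w|\lesssim u$ in $6B\cap\Omega$.

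For $\eta\in\Delta$ and $s<r$, the zero extension of $u$ vanishes on a fixed proportion of $B(\eta,s)$. The Poincar\'e inequality and \eqref{E:tent} give
\[
\int_{B(\eta,s)}u\lesssim s\int_{B(\eta,2s)\cap\Omega}|\nabla u|\lesssim s^{m+2}M(\Nt(\nabla u))(\eta).
\]
Thus $\M_rw\lesssim M(\Nt(\nabla u))$ on $\Delta$, and $(V)_p$ follows.

\step{3}{$(V)_p$ implies $(D^*)_{p'}$.}
Take $q>p$ from Step 1. Given $x\in\Omega$ and $\eta\in\Sigma$, let $B=B(\eta,r)$ with $r=d(\eta,x)/(16K_0)$. Apply $(V)_q$ to $G_x$ on $B$. By Lemma \ref{L:comp}(3) and (4), $\omega^{*x}$ has a density $k$ with
\[
\Big(\fint_\Delta k^q\,d\sigma\Big)^{1/q}\lesssim r^{-m}\omega^{*x}(4K_0\Delta)\lesssim r^{-m}(\delta(x)/r)^\alpha.
\]
The last bound is Lemma \ref{L:std}(3) at a boundary point nearest to $x$. Each set $\{\eta:d(\eta,x)\sim2^j\delta(x)\}$ is covered by boundedly many such balls. H\"older's inequality and summation over $j\ge0$ give $N(u_f^*)\lesssim M(|f|^{q'})^{1/q'}$. Since $q'<p'$, this proves $(D^*)_{p'}$.

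\step{4}{$(D^*)_{p'}$ implies $(V)_p$.}
Let $B$ have radius $r\ll R_0$. Let $w$ be a solution in $8B\cap\Omega$ vanishing on $8\Delta$, with $|w|\le1$. Define a measure on $\frac32\Delta$ by
\begin{equation}\label{E:mu}
\mu=r^{-m-1}\int_{\Omega\cap(5B\setminus2B)}\omega^{*x}\,dx.
\end{equation}
Let $B'=B(\eta,s)$ with $\eta\in\Delta$ and $s\le r/(2K_0)$, and put $v=G^*(\one_{B'}\operatorname{sgn}w)$. Take a cut-off $\one_{3B}\le\chi\le\one_{4B}$ with $|\nabla\chi|\lesssim1/r$. Both $v$ and $w$ solve homogeneous equations in $\Omega\cap(5B\setminus\overline{2B})$. By Lemmas \ref{L:std}(1) and \ref{L:comp}(2),
\begin{align*}
\int_{B'}|w|=\int A\nabla(\chi w)\cdot\nabla v&=\int(wA\nabla\chi\cdot\nabla v-vA\nabla w\cdot\nabla\chi)\\
&\lesssim r^{-2}\int_{5B\setminus2B}|v|\lesssim s^2r^{m-1}\mu(K_0\Delta').
\end{align*}
So $\M_rw\lesssim r^{-1}+r^{m-1}M\mu$ on $\Delta$. Consequently $(V)_p$ holds as soon as
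\begin{equation}\label{E:crit}
\mu\ll\sigma\quad\text{and}\quad\|d\mu/d\sigma\|_{L^p}\lesssim r^{-m/p'}.
\end{equation}
For $0\le\phi\in C_c(\frac32\Delta)$, \eqref{E:tent} and $(D^*)_{p'}$ give
\[
\int\phi\,d\mu\lesssim r^{-m}\int_{C\Delta}N(u^*_\phi)\,d\sigma\lesssim r^{-m/p'}\|\phi\|_{L^{p'}},
\]
which is \eqref{E:crit}.

\step{5}{An endpoint estimate for Lipschitz data.}
Define the seminorm
\[
[u]=\sup\sum_is_i^{-2}I(u,B_i),
\]
where the supremum runs over finite families of boundary balls $B_i$, of radii $s_i\le2R_0$, with the $K_0B_i$ disjoint. By \eqref{E:sharp} and Vitali's lemma,
\begin{equation}\label{E:weak}
\lambda\,\sigma\{\M u>\lambda\}\lesssim[u].
\end{equation}
We claim that if $f$ is $1$-Lipschitz and $O=\{f\ne0\}\subset\Sigma$ has finite measure, then
\begin{equation}\label{E:end}
[u_f]\lesssim\sigma(O).
\end{equation}
Such an $f$ belongs to $C_0(\Sigma)$ by Ahlfors regularity, so $u_f$ is defined.

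\step{5.a}{Data supported in one ball.}
Let $f,F,E,B,r$ be as in Lemma \ref{L:ext}, and fix a family $B_i$. The balls with $s_i\le r$ that meet $2B$ contribute $O(\sum s_i^m)=O(r^m)$ to $[F]$. Those with $s_i>r$ contribute at most $r^{-2}\int|F|\lesssim r^m$. So $[F]\lesssim r^m$.

Now put
\[
w=u_f-F\in\dot W_0,\qquad h=\sum_is_i^{-2}\one_{B_i}\operatorname{sgn}w,\qquad v=G^*h.
\]
The measure $\delta|h|\,dx$ is Carleson. Indeed, in a boundary ball of radius $\rho$, the $B_i$ with $s_i\le\rho$ contribute $O(\sum s_i^m)=O(\rho^m)$, while $\delta|h|\le1/\rho$ on the others. By Lemma \ref{L:comp}(2) and disjointness,
\[
|v(x)|\lesssim\sum_i\omega^{*x}(K_0\Delta_i)\le1.
\]
Hence Lemma \ref{L:CME} applies to $v$, and
\begin{align*}
\sum_is_i^{-2}\int_{B_i}|w|&=\int A\nabla w\cdot\nabla v=-\int A\nabla F\cdot\nabla v=-\int E\cdot\nabla v\\
&\le\Big(\int_{2B\cap\Omega}\frac{|E|^2}\delta\Big)^{1/2}\Big(\int_{2B\cap\Omega}\delta|\nabla v|^2\Big)^{1/2}\lesssim r^m.
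\end{align*}
Therefore $[u_f]\le[F]+[w]\lesssim r^m$.

\step{5.b}{Proof of \eqref{E:end}.}
If $O=\Sigma$, then $\Sigma$ is bounded, and we subtract a constant and use Step 5.a. Otherwise take a Whitney cover of $O$ by balls $\Delta(\eta_j,\rho_j)$ with $\rho_j=d(\eta_j,\Sigma\setminus O)/10$ and $\sum\rho_j^m\lesssim\sigma(O)$. Let $\chi_j$ be a $C/\rho_j$-Lipschitz partition of unity supported in the doubled balls.

The function $f^\epsilon=(|f|-\epsilon)_+\operatorname{sgn}f$ has compact support in $O$. It is a finite sum of the pieces $\chi_jf^\epsilon$, and each is a bounded multiple of a function covered by Step 5.a. So $[u_{f^\epsilon}]\lesssim\sigma(O)$. Since $u_{f^\epsilon}\to u_f$ uniformly, \eqref{E:end} follows.

\step{6}{A good-$\lambda$ inequality.}
Assume $(V)_q$. We show that for $f$ as in \eqref{E:end},
\begin{equation}\label{E:restr}
\|\M u_f\|_{L^s}^s\lesssim\sigma\{f\ne0\},\qquad1<s<q.
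\end{equation}
Let $u=u_f$ and $O_\lambda=\{\M u>\lambda\}$, an open set. By Step 5, $\sigma(O_\lambda)\lesssim\lambda^{-1}\sigma\{f\ne0\}$. In particular $O_\lambda\ne\Sigma$ once $\lambda$ exceeds a large constant. For such $\lambda$ take a Whitney cover of $O_\lambda$ by balls $\Delta_j=\Delta(\eta_j,\rho_j)$ as above.

There is a point outside $O_\lambda$ at distance $10\rho_j$ from $\eta_j$, and $f$ is $1$-Lipschitz. Hence
\begin{equation}\label{E:large}
\rho^{-m-2}\int_{B(\eta,\rho)\cap\Omega}|u-f(\eta)|\lesssim\lambda\qquad(\eta\in\Delta_j,\ \rho\ge\rho_j).
\end{equation}
Let $f_j$ be the product of $f-f(\eta_j)$ with a cut-off equal to $1$ on $4\Delta_j$ and supported in $5\Delta_j$. It is $C$-Lipschitz and $|u_{f_j}|\le5\rho_j$. The solution $w_j=u-f(\eta_j)-u_{f_j}$ vanishes on $4\Delta_j$, and $\rho_j^{-m-2}\int_{4B_j}|w_j|\lesssim\lambda$ by \eqref{E:large}. On $\Delta_j$ we have
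\[
\M u\le C\lambda+\M u_{f_j}+\M_{\rho_j}w_j.
\]
Apply Step 5 to $f_j$ and $(V)_q$ to $w_j$, and sum in $j$. For large $K$ this gives
\[
\sigma(O_{K\lambda})\le C\big((K\lambda)^{-1}+K^{-q}\big)\sigma(O_\lambda),
\]
with $C$ independent of $K$. Given $s<s_1<q$, fix $K$ with $2CK^{-q}\le K^{-s_1}$. Then $\sigma(O_{K\lambda})\le K^{-s_1}\sigma(O_\lambda)$ for all $\lambda\ge K^q$. Therefore $\sigma(O_\lambda)\lesssim\min(\lambda^{-1},\lambda^{-s_1})\,\sigma\{f\ne0\}$, and \eqref{E:restr} follows.

\step{7}{General data.}
Let $f$ be Lipschitz with compact support, and let $g\in L^p$ be a Haj\l asz gradient, where $1\le p<\infty$. Set $g=\infty$ on the exceptional null set, and then truncate $g$ at the Lipschitz constant of $f$. Let $f_k$ be a $2^{k+1}$-Lipschitz extension of $f|_{\{g\le2^k\}}$, with $f_k=0$ if this set is empty. Put $t_k=\sigma\{g>2^k\}$. Then $f_k=f$ for large $k$, and
\[
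\sigma\{f_{k+1}\ne f_k\}\le t_k,\qquad\sigma\{f_k\ne0\}\le t_k+\sigma(\supp f).
\]

If $p=1$, then \eqref{E:end} gives $[u_f]\lesssim2^k\sigma(\supp f)+\sum_{j\ge k}2^jt_j$. Letting $k\to-\infty$, we get $[u_f]\lesssim\|g\|_{L^1}$. With \eqref{E:weak} and \eqref{E:NM}, this proves part (1).

Now assume $(V)_q$ and let $1<p_1<p<p_2<q$. By \eqref{E:restr}, $\|\M u_{f_k}\|_{L^{p_2}}\to0$ as $k\to-\infty$. So $\M u_f\le\sum_kU_k$ almost everywhere, where $U_k=\M u_{f_{k+1}-f_k}$ and $\|U_k\|_{L^{p_i}}\lesssim2^kt_k^{1/p_i}$. Put $c_k=2^{kp}t_k$. Splitting the sum at $k=j$ and using Chebyshev's inequality, we obtain
\[
2^{jp}\sigma\{\M u_f>2^j\}\lesssim\Big(\sum_{k\le j}2^{(k-j)(1-p/p_2)}c_k^{1/p_2}\Big)^{p_2}+\Big(\sum_{k>j}2^{(k-j)(1-p/p_1)}c_k^{1/p_1}\Big)^{p_1}.
\]
Summing in $j$ with Young's inequality gives $\|\M u_f\|_{L^p}^p\lesssim\sum c_k\lesssim\|g\|_{L^p}^p$. By \eqref{E:NM}, we have shown that
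\begin{equation}\label{E:VR}
(V)_q\ \Longrightarrow\ (R)_p\quad\text{for all }1<p<q.
\end{equation}
Together with Steps 1--4, this proves part (2). \qed

\section{Proof of Theorem \ref{T:CAD} and Corollary \ref{C:graph}}

\begin{proof}[Proof of Theorem \ref{T:CAD}]
By \eqref{E:VR} it suffices to verify \eqref{E:crit} for some $p>1$. We deduce it from Lemma \ref{L:CME} by a known mechanism: see \cite{KKPT16}, and \cite{GMT18} for the use of random signs.

\step{1}{Reduction to one pole.}
Let $B=B(\xi,r)$ with $r\ll R_0$. Let $P$ be an interior corkscrew point of a fixed, sufficiently large multiple of $B$, and put $\omega=\omega^{*P}$. Apply Lemma \ref{L:carl} on small balls, and Harnack's inequality, to non-negative solutions with data supported in $\frac32\Delta$. This shows that the measure \eqref{E:mu} satisfies $\mu\lesssim\omega$.

By Lemma \ref{L:comp}(3), and Lemma \ref{L:carl} applied to $G_P$, the measure $\omega$ is doubling on surface balls of radius $O(r)$ within distance $O(r)$ of $\xi$. Cover $\frac32\Delta$ by boundedly many dyadic cubes of size $\sim r$, and let $Q_0$ be one of them.

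\step{2}{A packing estimate.}
Let $Q\subset Q_0$ be a cube. Let $\mathcal S$ be a family of subcubes of $Q$ with disjoint subsets $E_R\subset R$ satisfying $\omega(E_R)\ge\omega(R)/2$. We claim that
\begin{equation}\label{E:pack}
\sum_{R\in\mathcal S}\sigma(R)\lesssim\sigma(Q).
\end{equation}
We may assume that $\mathcal S$ is finite. Let $B_R\supset R$ be a boundary ball whose radius $r_R$ is comparable to the size of $R$. By inner regularity there are Lipschitz functions $0\le\psi_R\le\one_{B_R}$ with disjoint supports and $\int\psi_R\,d\omega\ge\omega(R)/3$.

Let $u_R=u^*_{\psi_R}$, and let $t_R$ be its maximum on $\overline\Omega\cap\partial(2B_R)$. By the maximum principle, $u_R\le2t_Ru^*_{\phi_{2B_R}}$ outside $2B_R$. Evaluating at $P$ and using doubling, we get $t_R\gtrsim1$. By Lemma \ref{L:std}(3), the maximum is attained at a point where $\delta\gtrsim r_R$. The same lemma, near a boundary point in $CB_R\setminus3B_R$, gives a corkscrew point with $\delta\gtrsim r_R$ and $u_R\le t_R/2$. Join the two points by a Harnack chain. Lemma \ref{L:std}(1) and the Poincar\'e inequality give
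\[
\sigma(R)\lesssim\int_{C'B_R\cap\Omega}\delta|\nabla u_R|^2.
\]
Every sum $\sum\pm u_R$ is bounded by $1$. Applying Lemma \ref{L:CME} to it and averaging over the signs proves \eqref{E:pack}.

\step{3}{The reverse H\"older inequality.}
Put $\Theta(R)=\omega(R)/\sigma(R)$. Starting from $Q$, select inside each selected cube $R$ the maximal cubes $R'$ with $\Theta(R')<\Theta(R)/2$. They carry at most half of $\omega(R)$, so \eqref{E:pack} applies to the selected cubes. Thus, for a fixed large $k$, the union $O_k$ of the $k$th generation has $\sigma(O_k)\le\sigma(Q)/4$. By doubling, every subcube of $Q$ meeting $Q\setminus O_k$ has $\Theta\gtrsim\Theta(Q)$. Outer regularity now gives $c>0$ such that
\[
E\subset Q,\quad\sigma(E)\ge\sigma(Q)/2\quad\Longrightarrow\quad\omega(E)\ge c\,\omega(Q).
\]

We finish as in \cite{CF74}. Let $H_j$ be the union of the maximal subcubes of $Q_0$ with $\Theta>K^j\Theta(Q_0)$. For large $K$, the set $H_{j+1}$ takes at most half of the $\sigma$-measure of each cube of $H_j$. Hence $\omega(H_j)\le(1-c)^j\omega(Q_0)$. It follows that $\omega\ll\sigma$ on $Q_0$, and that $(\fint_{Q_0}(d\omega/d\sigma)^p\,d\sigma)^{1/p}\lesssim\Theta(Q_0)\lesssim r^{-m}$ whenever $K^{p-1}(1-c)<1$. This gives \eqref{E:crit}.
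\end{proof}

\begin{proof}[Proof of Corollary \ref{C:graph}]
By Lemma \ref{L:graph}(1), $d(\xi\exp(se_0),\Sigma)\sim|s|$ for $\xi\in\Sigma$, so $\Omega$ is admissible. If $x,y\in\Omega$ and $s=Kd(x,y)$, then $d(x\exp(se_0),y\exp(se_0))\lesssim K^{1/2}d(x,y)$. For large $K$, two $e_0$-segments and a geodesic between their ends form the required curve. So $\Omega$ is a chord-arc domain.

The graph has a vertical tangent hyperplane almost everywhere \cite{FSS11}, and at such points $\lip f\le|\nabla_Tf|$ for $f\in C^1$. Theorem \ref{T:CAD} and Lemma \ref{L:PI} give the first assertion.

Now let $\Omega=\mathcal O\times\R$ be a flag domain and $A=I$. Let $h$ be a positive Euclidean harmonic function in $\mathcal O$ vanishing on $\partial\mathcal O$. Viewed as a function independent of $t$, it solves $Lh=0$. With $B$ and $P$ as above, normalise $h(P)=1$. The maximum principle gives $G_P\lesssim r^{1-m}h$.

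The measure $\sigma$ is comparable to the product of surface measure on $\partial\mathcal O$ and $dt$. Dahlberg's theorem \cite{Dah77}, together with the Euclidean comparison of Green function and harmonic measure, therefore gives $\|\M_rh\|_{L^q(2\Delta)}\lesssim r^{m/q-1}$ for some $q>2$. By Lemma \ref{L:comp}(4) and $\mu\lesssim\omega^{*P}$, \eqref{E:crit} holds with exponent $q$. Hence we can take $p_0=q$.

Finally, let $\mathcal O$ be a wedge of opening $\pi/\alpha$, where $1/2<\alpha<1$, and let $h=\rho^\alpha\sin(\alpha\phi)$ in polar coordinates. Then $\M_1h\gtrsim\rho^{\alpha-1}$ near the edge. So $(V)_p$, and with it $(R)_p$, fails when $(1-\alpha)p\ge1$. For each $p>2$ there is such an $\alpha$.
\end{proof}

\begin{proposition}\label{P:H1}
For the sub-Laplacian in $\Omega=\{z_1>0\}\subset\He^1$ and every $1<p<\infty$, the problem $(D^*)_{p'}$ is solvable and $(R)_p$, with data in $\dot M^{1,p}$, is not.
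\end{proposition}

\begin{proof}
In the coordinates $z_1$, $z_2$, $\tau=t+z_1z_2/2$ we have $L=\partial_1^2+(\partial_2+z_1\partial_\tau)^2$. The function $4z_1-2z_1^2+z_2^2+\tau^2$ is a non-negative supersolution in $(0,1)\times(-1,1)^2$, and is at least $1$ on all faces except $z_1=0$. Use it and its translates and dilates as barriers. A solution $w$ in $KB\cap\Omega$ vanishing on $K\Delta$ then satisfies $|w|\lesssim(\delta/r)\sup_{KB}|w|$ in $B$. So $(V)_p$ holds, and hence $(D^*)_{p'}$.

Let $v$ be the positive decreasing solution of $v''(s)=s^2v(s)$ on $[0,\infty)$ with $v(0)=1$. Then $v'(0)<0$, and
\[
U_k=\sum_{j=1}^k2^{-j}v(2^jz_1)\cos(4^j\tau)
\]
is a solution bounded by $1$. Its boundary values are uniformly $\frac12$-H\"older in $t$, hence uniformly Lipschitz for $d$. Let $f_k=\chi U_k$, where $\chi$ is a fixed cut-off equal to $1$ on $\Delta(0,K)$. The $f_k$ are bounded in $\dot M^{1,p}$, and $|U_k-u_{f_k}|\lesssim\delta$ in $B(0,1)$. Difference quotients in $z_1$ and interior gradient estimates give
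\[
\Big|\sum_{j=1}^k\cos(4^jt)\Big|\lesssim1+\Nt(\nabla u_{f_k})\quad\text{on }\Delta(0,1).
\]
The $L^p$ norm of this lacunary sum is comparable to $\sqrt k$, so $(R)_p$ fails.
\end{proof}

\end{document}
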